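\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\fU}{{\mathfrak U}}
\newcommand{\sA}{{\mathscr A}}
\newcommand{\Xbar}{\overline{X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
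\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title[Almost all Brauer classes obstruct]{Almost all transcendental Brauer classes on a K3 surface obstruct weak approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any K3 surface over a number field. We prove that all but finitely many classes in its geometric Brauer group obstruct weak approximation over every number field to which they descend and over which $X$ has an adelic point. Moreover, the conditions imposed by different classes are essentially independent: over any finite extension $L$, the Brauer-Manin set occupies a proportion at most $C/\#(\Br X_L/\Br L)$ of the adelic points, where $C$ depends only on $X$. We make no assumption on the Picard rank or the reduction of $X$.
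\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

Let $X$ be a K3 surface over a number field $k$, and let $L/k$ be a finite extension with $X(\bA_L)\neq\emptyset$. The group $\Br X_L/\Br L$ is finite~\cite{SZ}, and summing local invariants defines a map
\[
\ev\colon X(\bA_L)\to \Hom(\Br X_L/\Br L,\bQ/\bZ).
\]
The fiber over $0$ is the \defi{Brauer-Manin set} $X(\bA_L)^{\Br}$, which contains the closure of $X(L)$. A class $\sA\in\Br X_L$ \defi{obstructs weak approximation} if $\ev(x)(\sA)\neq 0$ for some adelic point $x$.

As $L$ varies, the algebraic part of $\Br X_L/\Br L$ stays bounded. The transcendental part does not, because every element of $\Br\Xbar\simeq(\bQ/\bZ)^{22-\rho}$ descends to some number field; here $\rho$ is the geometric Picard rank. One would like to know how much of this large group actually constrains rational points.

Hassett, V\'arilly-Alvarado and Varilly~\cite{HVV} found a quaternion class that obstructs weak approximation on a K3 surface over $\bQ$ with $\rho=1$, and a counterexample to the Hasse principle followed in~\cite{HV}. Bright and Newton~\cite{BN} proved the first general theorem: if a variety has good ordinary reduction above $p$ and a nonzero $2$-form, then \emph{some} class of $p$-power order obstructs weak approximation over \emph{some} finite extension. Pagano~\cite{Pagano} gave an example over $\bQ$. Ambrosi, Newton and Pagano~\cite{ANP} removed the ordinarity hypothesis, assuming good reduction and a condition on Hodge numbers.

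We show that for K3 surfaces the whole Brauer group contributes, up to a bounded factor, and that no further extension of the field is needed. A nonzero $2$-form on $X$ gives a measure on each $X(L_w)$, which we scale to a probability measure $\mu_w$. Put $\mu=\prod_w\mu_w$.

\begin{theorem}\label{thm:Main}
Let $X$ be a K3 surface over a number field $k$. There are constants $C$ and $N$ such that the following statements hold for every finite extension $L/k$ with $X(\bA_L)\neq\emptyset$.
\begin{enumerate}
\item Every $\sA\in\Br X_L$ whose image in $\Br\Xbar$ has order greater than $N$ obstructs weak approximation on $X_L$.
\item We have
\[
\mu\big(X(\bA_L)^{\Br}\big)\ \leq\ \frac{C}{\#(\Br X_L/\Br L)},
\]
and the same bound holds for every fiber of $\ev$.
\end{enumerate}
\end{theorem}

Only finitely many elements of $\Br\Xbar$ have order at most $N$, which explains the title. The bound on the fibers is optimal apart from the value of $C$, since their measures add up to $1$. It implies that $X_L$ can satisfy weak approximation only if $\#(\Br X_L/\Br L)\le C$.

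Both parts follow from an estimate for a character sum. Write $\psi(t)=\exp(2\pi i t)$.

\begin{theorem}\label{thm:Fourier}
Let $X$ be a K3 surface over a number field $k$. There is a constant $N$ with the following property. If $L/k$ is finite, $X(\bA_L)\ne\emptyset$, and the image of $\sA\in\Br X_L$ in $\Br\Xbar$ has order $n$, then
\[
\left|\int_{X(\bA_L)}\psi\big(\ev(x)(\sA)\big)\,d\mu(x)\right|\ \le\ \left(\frac{N}{n}\right)^{[L:k]/1008}.
\]
\end{theorem}

There is also a consequence for the Chow group $A_0$ of zero-cycles of degree zero. The Bloch-Beilinson conjectures predict that $A_0(\Xbar)=0$. Over number fields, however, these groups are as far from bounded as possible.

\begin{corollary}\label{cor:Chow}
Let $X$ be a K3 surface over a number field $k$. Every finite abelian group is a quotient of $A_0(X_M)$ for some finite extension $M/k$.
\end{corollary}

The proof takes place at the primes $p$ dividing $n$. A Brauer class has a Hodge-Tate period at each embedding $\bar k\hookrightarrow\bC_p$. Any one of these periods may be small. Using the open image theorem of Cadoret and Moonen~\cite{CM}, we show that a fixed proportion of them are large. Where the period is large, the class remains wildly ramified on a long chain of shrinking balls around each local point. Its Swan conductor therefore has to decrease slowly at many steps of the chain. At such a step the refined Swan conductor is a polynomial form of degree at most one, and this forces cancellation in the integral, even when the residue field is tiny.

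The idea of relating wild classes to $2$-forms through $p$-adic Hodge theory is due to~\cite{BN} and~\cite{ANP}. We rely on the evaluation formulas of~\cite{BN}, and we follow that paper in applying Kato's integrality theorem~\cite{Kato} on a blow-up. Open image theorems were applied to the size of Brauer groups in~\cite{OS}.

\subsection{Outline of the Paper}
In \S\ref{S:hodge} we define the periods and show that many of them are large. In \S\ref{S:swan} we recall what we need about Swan conductors and compare them with periods. In \S\ref{S:balls} we attach smooth models to $p$-adic balls and study how the conductor changes as a ball shrinks. We estimate the local integrals in \S\ref{S:local} and prove the results above in \S\ref{S:proof}.

\subsection{Notation}
Fix $\bar k\subset\bC$, and put $\Gamma=\Gal(\bar k/k)$ and $\Xbar=X_{\bar k}$. Fix a nonzero $\omega\in H^0(X,\Omega^2_X)$ and an embedding $X\subset\bP^r_k$, and let $\calX$ be the closure of $X$ in $\bP^r_{\calO_k}$. Let $h$ be the order of the image of $\Gamma$ in $\Aut(\Pic\Xbar)$. A prime $p$ is \defi{good} if $p\ge 97$, $p\nmid h$, and above $p$ the scheme $\calX$ is smooth with K3 fibers and $\omega$ generates $\Omega^2_{\calX/\calO_k}$. Almost all primes, meaning all but finitely many, are good.

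Put $\Lambda=H^2(X(\bC),\bZ(1))/\Pic\Xbar$, a free group of rank at most $21$, and $\Lambda_p=\Lambda\otimes\bZ_p$. The Kummer sequence identifies the $p$-primary part of $\Br\Xbar$ with $\Lambda_p\otimes\bQ_p/\bZ_p$. An element of order $p^m>1$ has the form $\alpha/p^m$, with $\alpha$ \defi{primitive}, i.e., $\alpha\in\Lambda_p\setminus p\Lambda_p$.

The valuation on $\bC_p$ is normalized by $\val(p)=1$. For a finite extension $K/\bQ_p$ we write $\pi$ for a uniformizer, $e$ for the absolute ramification index, and $\bF$ for the residue field, of order $q$. Thus $q^e=p^{[K:\bQ_p]}$.

\section{Hodge-Tate periods of Brauer classes}\label{S:hodge}

\subsection{Integrality}
Fix a basis of $\bZ_p(1)$ over $\bC_p$ and use it to suppress Tate twists of coherent sheaves. For a smooth rigid space $V$ over $\bC_p$, the second direct image of $\widehat\calO_V$ from the pro-\'etale site to the \'etale site is $\Omega^2_V$ \cite[Proposition~3.23]{ScholzeSurvey}. This gives the functorial \defi{Hodge-Tate map}
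\[
\HT\colon H^2(V,\bZ_p(1))\to H^2(V,\widehat\calO_V)\to H^0(V,\Omega^2_V).
\]
It kills classes of line bundles, since these vanish locally on $V$. When $V$ is projective, its image spans $H^0(V,\Omega^2_V)$, by the Hodge-Tate decomposition.

\begin{lemma}\label{lem:integral}
Let $\fU$ be a smooth formal scheme over $\calO_{\bC_p}$, with generic fiber $V$.
\begin{enumerate}
\item The image of $\HT$ lies in $H^0(\fU,\Omega^2_\fU)$.
\item If $\fU$ is proper with K3 special fiber and $\omega$ generates $\Omega^2_\fU$, then the image contains a form $\lambda\omega$ with $\val(\lambda)\le 2/(p-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be the map from the pro-\'etale site of $V$ to the Zariski site of $\fU$. By \cite[Theorems~8.3 and~8.7]{BMS}, the complex $\widetilde\Omega=L\eta_{\zeta_p-1}R\nu_*\widehat\calO_V^+$ has cohomology sheaves
\[
\mathcal H^i(\widetilde\Omega)\simeq R^i\nu_*\widehat\calO^+_V/(\text{torsion})\simeq\Omega^i_\fU .
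\]
In \'etale toric coordinates $T_j$, cup products of Kummer classes of the $T_j$ correspond to wedge products of the $d\log T_j$. This gives (1).

In (2) we have $H^2(\fU,\Omega^1_\fU)=H^3(\fU,\calO_\fU)=0$, so $\omega$ lifts to $H^2(\fU,\widetilde\Omega)$. The natural map $\widetilde\Omega\to R\nu_*\widehat\calO_V^+$ induces multiplication by $(\zeta_p-1)^2$ in degree two. Hence $(\zeta_p-1)^2\omega$ comes from $H^2(V,\widehat\calO^+_V)$. By the primitive comparison theorem \cite[Theorem~5.1]{Scholze}, the map
\[
H^2(V,\bZ_p)\otimes\calO_{\bC_p}\to H^2(V,\widehat\calO_V^+)
\]
is an almost isomorphism. Since $H^2(V,\bZ_p)$ is finitely generated, (2) follows.
\end{proof}

For any field embedding $\iota\colon\bar k\hookrightarrow\bC_p$, apply $\HT$ to $\Xbar\otimes_\iota\bC_p$ and write $\HT(\alpha)=\lambda_\iota(\alpha)\,\omega$. We obtain a nonzero $\bZ_p$-linear map
\[
\lambda_\iota\colon\Lambda_p\to\bC_p,
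\]
the \defi{period} at $\iota$. Since $X$ and $\omega$ are defined over $k$, we have
\begin{equation}\label{eq:equivariance}
\lambda_{\iota\sigma}(\alpha)=\lambda_\iota(\sigma\alpha)\qquad(\sigma\in\Gamma).
\end{equation}

\subsection{Galois-stable subgroups}
The Hodge structure $\Lambda_\bQ$ is simple, and its endomorphism algebra $E$ is a number field~\cite{Zarhin}.

\begin{lemma}\label{lem:stable}
\
\begin{enumerate}
\item Every $\Gamma$-stable subspace of $\Lambda_p\otimes\bQ_p$ is the image of an idempotent of $E\otimes\bQ_p$. For almost all $p$, every $\Gamma$-stable subgroup of $\Lambda/p$ is the image of an idempotent of $\calO_E\otimes\bZ_p$.
\item For every nonzero idempotent $u\in E\otimes\bQ_p$ there is an $\iota$ with $\lambda_\iota\circ u=\lambda_\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $G$ be the Mumford-Tate group of $\Lambda_\bQ$. By \cite[Theorem~6.6]{CM}, an open subgroup of $\Gamma$ maps onto an open subgroup of the group of finite adelic points of $G$. The representation $\Lambda_\bQ$ of $G$ is simple with commutant $E$, and $G(\bQ)$ is Zariski dense in $G$. So finitely many elements $g_i\in G(\bQ)$ span $\End_E(\Lambda_\bQ)$.

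An open subgroup of $G(\bQ_p)$ is Zariski dense. A $\Gamma$-stable subspace of $\Lambda_p\otimes\bQ_p$ is therefore stable under all $(E\otimes\bQ_p)$-linear endomorphisms, which gives the first claim. For almost all $p$, the ring $\calO_E/p$ is a product of fields, $\Lambda_p$ is a free $(\calO_E\otimes\bZ_p)$-module, and the $g_i$ lie in the image of $\Gamma$ in $\Aut(\Lambda_p)$ and span $\End_{\calO_E\otimes\bZ_p}(\Lambda_p)$. This gives the second claim.

(2) Extend $a\in E$ by zero on $\Pic\Xbar\otimes\bQ$. The resulting Hodge class on $X_\bC\times X_\bC$ is a motivated cycle defined over $\bar k$ \cite[Th\'eor\`emes~0.6.2 and~7.1, \S2.5]{Andre}. Motivated cycles are built from algebraic cycles and Lefschetz involutions, so they are compatible with the $p$-adic comparison isomorphisms. Let $\epsilon\colon E\hookrightarrow\bar k$ be given by the action of $E$ on $H^0(\Xbar,\Omega^2)$. Then
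\[
\lambda_\iota(a\alpha)=\iota(\epsilon(a))\,\lambda_\iota(\alpha).
\]
Every embedding $E\hookrightarrow\bC_p$ has the form $\iota\circ\epsilon$. Choose one whose extension to $E\otimes\bQ_p$ sends $u$ to $1$.
\end{proof}

\subsection{Many periods are large}

\begin{proposition}\label{prop:large}
There are positive numbers $\theta_p$, with $\theta_p=1/12$ for almost all $p$, that have the following property. Let $\alpha\in\Lambda_p$ be primitive and let $L\subset\bar k$ be finite over $k$. Let $\Sigma$ be the set of places of $L$ induced by some $\iota$ with $\val\lambda_\iota(\alpha)<\theta_p$. Then
\[
\sum_{w\in\Sigma}[L_w:\bQ_p]\ \ge\ \frac{[L:k]}{21}.
\]
\end{proposition}

\begin{proof}
We first choose $\theta_p$ so that each primitive $\alpha$ has at least one such $\iota$.

The common kernel of the $\lambda_\iota$ in $\Lambda_p\otimes\bQ_p$ is $\Gamma$-stable by~\eqref{eq:equivariance}. If it were nonzero, Lemma~\ref{lem:stable} would force some $\lambda_\iota$ to vanish identically. Hence the open sets $\{\val\lambda_\iota<\theta\}$, for varying $\iota$ and $\theta$, cover the compact set of primitive vectors. This provides some $\theta_p$ for every $p$.

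Now let $p$ be good and large enough for Lemma~\ref{lem:stable}(1). The periods are integral by Lemma~\ref{lem:integral}(1), so
\[
W=\{\alpha\in\Lambda/p:\ \val\lambda_\iota(\alpha)\ge 1/12\text{ for all }\iota\}
\]
is a well-defined $\Gamma$-stable subgroup. If $W\neq0$, then Lemma~\ref{lem:stable} gives an $\iota$ with $\val\lambda_\iota\ge1/12$ on all of $\Lambda_p$. This contradicts Lemma~\ref{lem:integral}(2), because $2/(p-1)<1/12$. So we may take $\theta_p=1/12$.

Fix $\alpha$, fix $\iota$ with $\val\lambda_\iota(\alpha)<\theta_p$, and put
\[
U=\{\sigma\in\Gamma:\ \val\lambda_{\iota\sigma}(\alpha)<\theta_p\}.
\]
By Nakayama's lemma, the $\bZ_p$-span of $\Gamma\alpha$ has generators $\gamma_1\alpha,\dots,\gamma_{21}\alpha$ with $\gamma_i\in\Gamma$. For any $\sigma\in\Gamma$, the vectors $\sigma\gamma_i\alpha$ generate the same module, which contains $\alpha$. By~\eqref{eq:equivariance}, $\sigma\gamma_i\in U$ for some $i$. Thus $U$ has Haar measure at least $1/21$. Finally, let $v$ be the place of $k$ induced by $\iota$. The $\sigma$ for which $\iota\sigma$ induces a given place $w\mid v$ form a set of measure $[L_w:k_v]/[L:k]$. The inequality follows.
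\end{proof}

\section{Swan conductors and evaluation maps}\label{S:swan}

In \S\S\ref{S:swan}--\ref{S:local} we fix $\iota\colon\bar k\hookrightarrow\bC_p$ and a subfield $K\subset\bC_p$, finite over $\bQ_p$ and containing $\iota(k)$. We also fix $\sA\in\Br X_K$, and write the $p$-primary component of its geometric class as $\alpha/p^m$, with $\alpha\in\Lambda_p$ primitive and $m\geq 1$.

Let $\calU$ be a smooth $\calO_K$-scheme whose generic fiber is open in $X_K$ and whose special fiber $Y$ is geometrically irreducible. Kato~\cite{Kato} defines the \defi{Swan conductor} $\sw_Y\sA\in\bZ_{\geq 0}$. When $f=\sw_Y\sA$ is positive, he also defines the \defi{refined Swan conductor}, a nonzero logarithmic form
\[
\pi^{-f}\big(\beta_2+\beta_1\wedge d\log\pi\big),\qquad \beta_i\in\Omega^i_{\bF(Y)}.
\]
Neither changes when we add an element of $\Br K$ to $\sA$. We use the following facts; see also~\cite[\S2]{BN}.

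\begin{itemize}
\item[(S1)] We have $\sw_Y\sA=0$ if and only if $\sA$ vanishes over the fraction field of the strict henselization of $\calO_{\calU,Y}$ \cite[Proposition~6.1]{Kato}.
\item[(S2)] If $\sA$ is killed by an integer $d$ with $\val(d)=a$, then $\sw_Y\sA\le e\big(a+\frac1{p-1}\big)$. Indeed, the condition $\sw_Y\sA\le f$ is defined by the vanishing of the symbol $\{\sA,1+\pi^{f+1}T\}$ after henselizing along $\pi$. If $f+1>e\big(a+\frac1{p-1}\big)$, then $1+\pi^{f+1}T$ is a $d$-th power there.
\item[(S3)] We have $d\beta_1=\pm f\beta_2$ \cite[\S2]{BN}.
\item[(S4)] Let $R$ be an excellent regular local ring and let $t_1,\dots,t_j$ be part of a regular system of parameters. Suppose that a class in $\Br R[1/t_1\cdots t_j]$ has conductor $f_i$ along $t_i=0$, with $f_1>0$. Then its refined Swan conductor along $t_1=0$ is $t_1^{-f_1}\cdots t_j^{-f_j}$ times a form on that divisor with at most logarithmic poles along $t_1\cdots t_j=0$ \cite[Theorem~7.1]{Kato}. In particular, $\beta_1$ and $\beta_2$ are regular on $Y$.
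\end{itemize}

If $P,Q\in\calU(\calO_K)$ are congruent modulo $\pi^j$, write $[PQ]_j$ for the tangent vector $(Q-P)/\pi^j$ to $Y$ at their common reduction. Write $\Tr$ for the trace from $\bF$ to $\bF_p$.

\begin{theorem}[Bright and Newton {\cite[Theorem~B]{BN}}]\label{thm:BN}
Suppose that $f=\sw_Y\sA>0$, and let $P\in\calU(\calO_K)$.
\begin{enumerate}
\item If $Q\equiv P\bmod\pi^f$, then
\[
\inv\sA(Q)=\inv\sA(P)+\tfrac1p\Tr\beta_1([PQ]_f).
\]
\item Suppose that $\beta_1=0$ and $f\ge3$. There is a cotangent vector $\gamma$ at the reduction of $P$ such that, whenever $Q\equiv P\bmod\pi$ and $Q'\equiv Q\bmod\pi^{f-1}$,
\[
\inv\sA(Q')=\inv\sA(Q)+\tfrac1p\Tr\Big(\gamma([QQ']_{f-1})-\beta_2\big([PQ]_1,[QQ']_{f-1}\big)\Big).
\]
\end{enumerate}
\end{theorem}

The next lemma says that a class with a large period is wildly ramified on every model where $\omega$ is not too small.

\begin{lemma}\label{lem:tame}
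Suppose that $\omega$ vanishes to order $j\in\bZ$ along $Y$. If $\sw_Y\sA=0$, then
\[
\val\lambda_\iota(\alpha)+j/e\ \ge\ m.
\]
\end{lemma}

\begin{proof}
Lift $\alpha$ to $H^2(X_{\bar K},\bZ_p(1))$. For some finite extension $K'/K$, its reduction modulo $p^m$ comes from a class $\xi\in H^2(X_{K'},\mu_{p^m})$ whose image in $\Br X_{K'}$ is the $p$-primary component of $\sA_{K'}$. Let $R$ be the strict henselization of $\calO_{\calU,Y}$. The ring $R\otimes_{\calO_K}K'$ is a product of fields, so $\xi$ vanishes over it by (S1).

Hence there is an affine \'etale $\calU'\to\calU$, with nonempty special fiber, such that $\xi$ vanishes on $\calU'_{K'}$. Then $\alpha$ is divisible by $p^m$ in $H^2(\calU'_{\bar K},\bZ_p(1))$. Apply Lemma~\ref{lem:integral}(1) to the $p$-adic completion $\fU$ of $\calU'_{\calO_{\bC_p}}$. It gives $\lambda_\iota(\alpha)\omega\in p^mH^0(\fU,\Omega^2_\fU)$, as required.
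\end{proof}

\section{From $p$-adic balls to smooth models}\label{S:balls}

For $x\in X(K)=\calX(\calO_K)$ and $s\ge1$, let $B(x,s)$ be the set of points of $X(K)$ congruent to $x$ modulo $\pi^s$. We call it a ball of \defi{level} $s$. Let $\mu_K$ be the probability measure on $X(K)$ defined by $\omega$.

\subsection{Construction of the models}
The following version of the implicit function theorem takes the place of any hypothesis on the reduction of $X$.

\begin{lemma}\label{lem:models}
There is an integer $\delta\ge0$, depending only on $\calX$, $\omega$ and $p$, and equal to $0$ if $p$ is good, with the following property. For every $x\in X(K)$ and $s>e\delta$ there is a smooth $\calO_K$-scheme $\calU_s$, whose generic fiber is open in $X_K$, such that:
\begin{enumerate}
\item the special fiber $Y_s$ is $\bA^2_\bF$, and $\calU_s(\calO_K)=B(x,s)$;
\item $\calU_{s+1}$ is the complement of the proper transform of $Y_s$ in the blow-up of $\calU_s$ at the reduction of $x$;
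\item $\omega$ is $\pi^j$ times a generator of $\Omega^2_{\calU_s/\calO_K}$, with $j\le 2s+e\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Spec R$ run over the standard affine charts of $\calX\otimes\bZ_{(p)}$, with coordinates $y_1,\dots,y_r$ and a fixed finite set of defining equations. Since $X$ is smooth and $\omega$ vanishes nowhere, we can choose $\delta$ so that, on each chart, $p^\delta$ lies in the ideal generated by the Jacobian minors of size $r-2$, and $p^\delta dy_a\wedge dy_b\in R\omega$ for all $a,b$.

Choose a chart containing the section $x$. Among the minors of size $r-2$, choose one of least valuation at $x$; this valuation is at most $\delta$. Let $F$ be the corresponding vector of $r-2$ equations. Write its Jacobian at $x$ as $(J_0\mid J_1)$, where $\det J_0$ is the chosen minor. By Cramer's rule, $J_0^{-1}J_1$ is integral and $\pi^sJ_0^{-1}\equiv0\bmod\pi$. Substitute $y=x+\pi^sz$, and split $z=(z',z'')$ accordingly. The equations $\pi^{-s}J_0^{-1}F=0$ take the form
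\[
z'+J_0^{-1}J_1z''+\pi H(z)=0,
\]
with $H$ integral. They define a scheme that is smooth over $\calO_K$ along its special fiber, and that fiber is an affine plane.

Let $\calU_s$ be the closure of the affine piece of $X_K$ in the coordinates $z$. It is a closed subscheme of the scheme just described, has the same dimension, and meets its special fiber. So the two agree near the special fiber. This proves smoothness and (1), and (2) is the substitution $z\mapsto\pi z$.

Since $\omega$ has no zeros on the generic fiber, its divisor on $\calU_s$ is $jY_s$ for some $j$. Along $Y_s$, a generator of $\Omega^2$ is $\pi^{-2s}dy_a\wedge dy_b$ for suitable $a,b$. This is a regular multiple of $\pi^{-2s}p^{-\delta}\omega$, which gives (3).
\end{proof}

By (1) and (3), a ball of level $s>e\delta$ is the union of $q^2$ balls of level $s+1$, all of the same measure.

\subsection{Slow decrease of the conductor}
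Write $\phi=\psi\circ\inv\sA$, a function on $X(K)$ of absolute value $1$. Say that a ball $B$ of level $s$ is \defi{oscillating} if it contains a union $B'$ of balls of level $s+2$ such that
\[
\mu_K(B')\le\mu_K(B)/q\qquad\text{and}\qquad\int_{B\setminus B'}\phi\,d\mu_K=0.
\]

\begin{proposition}\label{prop:drop}
Fix $x\in X(K)$, and put $f_s=\sw_{Y_s}\sA$ for $s>e\delta$.
\begin{enumerate}
\item If $f_{s+1}\geq 1$, then $f_s-f_{s+1}\ge1$.
\item If $f_{s+1}\ge3$ and $f_s-f_{s+1}\le2$, then $B(x,s+1)$ is oscillating.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $f=f_{s+1}\geq 1$ and $d=f_s-f$. Let $t_1,t_2$ be the coordinates $z''$ on $\calU_s$, so that $z_i=t_i/\pi$ are affine coordinates on $Y_{s+1}$. By (S4), the refined Swan conductor on $Y_{s+1}$ has components
\[
\beta_1=b_1\,dz_1+b_2\,dz_2,\qquad\beta_2=c\,dz_1\wedge dz_2,\qquad b_1,b_2,c\in\bF[z_1,z_2].
\]
We claim that
\begin{equation}\label{eq:degrees}
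\deg b_1,\ \deg b_2\le d-1\qquad\text{and}\qquad\deg c\le d-2.
\end{equation}

In the blow-up of $\calU_s$, the exceptional divisor $\bP^2\supset Y_{s+1}$ meets the proper transform of $Y_s$ in the line at infinity. Near this line use the coordinates $t_1$, $u=\pi/t_1$ and $y=t_2/t_1$. The two divisors are $t_1=0$ and $u=0$, and
\[
t_1^{-f}u^{-f_s}=\pi^{-f}u^{-d}.
\]
A basis of the logarithmic $1$-forms is $d\log\pi$, $d\log u$, $dy$. By (S4), the coefficients of $\beta_1$ and $\beta_2$ in terms of $d\log u$ and $dy$ have poles of order at most $d$ along $u=0$. On the other hand, $z_1=1/u$ and $z_2=y/u$, so
\[
u\,dz_1=-d\log u,\qquad u\,dz_2=dy-y\,d\log u.
\]
These two forms generate the same module as $d\log u$ and $dy$. Hence $b_i/u$ and $c/u^2$ have poles of order at most $d$, which is~\eqref{eq:degrees}. The refined Swan conductor is nonzero, so (1) follows.

Now assume that $f\ge3$ and $d\le2$. We apply Theorem~\ref{thm:BN} to $\calU_{s+1}$.

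Suppose first that $\beta_1\ne0$. Its coefficients have degree at most one, so it vanishes at no more than $q$ of the $q^2$ points of $Y_{s+1}(\bF)$. Let $B'$ be the set of points reducing to these zeros. Outside $B'$, Theorem~\ref{thm:BN}(1) shows that on each congruence class modulo $\pi^f$ in $\calU_{s+1}(\calO_K)$ the function $\phi$ is a constant times a nontrivial character of $\bF^2$. Its integral over that class is zero.

Suppose next that $\beta_1=0$. Then $c$ is a nonzero constant, so $\beta_2$ is nondegenerate at every point. Choose a point $P$ above each point of $Y_{s+1}(\bF)$. In Theorem~\ref{thm:BN}(2), the linear form $\gamma-\beta_2([PQ]_1,\cdot)$ is zero for exactly one of the $q^2$ values of $[PQ]_1$. Let $B'$ be the set of points $Q$ that give this value. It is a union of congruence classes modulo $\pi^2$, of relative measure $q^{-2}$. Since $f-1\ge2$, its complement is a union of classes modulo $\pi^{f-1}$, and $\phi$ has integral zero over each of them.
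\end{proof}

\section{Evaluation of the local invariants}\label{S:local}

\begin{lemma}\label{lem:tree}
Let $B$ be a ball of level $s$, and let $s_1$ and $g$ be integers. Suppose that each point of $B$ lies in at least $g$ oscillating balls of levels between $s$ and $s_1$. Then
\[
\Big|\int_B\phi\,d\mu_K\Big|\le q^{-g/2}\mu_K(B).
\]
\end{lemma}

\begin{proof}
The bound is trivial when $g\le0$, and in particular when $s>s_1$. We use descending induction on $s$. If $B$ is not oscillating, apply the inductive hypothesis to the balls of level $s+1$ in $B$. If $B$ is oscillating, apply it with $g-2$ in place of $g$ to the balls of level $s+2$ in $B'$.
\end{proof}

\begin{proposition}\label{prop:local}
There are integers $\kappa_p\ge0$, almost all zero and independent of $\iota$, $K$ and $\sA$, with the following property. If $X(K)\ne\emptyset$ and $\val\lambda_\iota(\alpha)<\theta_p$, then
\[
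\Big|\int_{X(K)}\phi\,d\mu_K\Big|\ \le\ p^{-[K:\bQ_p]\max(m-\kappa_p,\,0)/48}.
\]
\end{proposition}

\begin{proof}
Fix $x\in X(K)$ and keep the notation $f_s$. Put
\[
s_0=e\delta+1,\qquad s_1=\lfloor e(m-\theta_p-\delta)/2\rfloor .
\]
By Lemmas~\ref{lem:tame} and~\ref{lem:models}(3), we have $f_s>0$ for $s_0\le s\le s_1$.

Next we bound $f_{s_0}$. The kernel of $\Br X_K/\Br K\to\Br X_{\bar K}$ embeds in $H^1(K,\Pic\Xbar)$, which is killed by $h$ because $\Pic\Xbar$ is torsion-free. So $\sA-\sA(x)$ is killed by an integer of valuation $m+\val(h)$, and (S2) gives
\[
f_{s_0}\le e\Big(m+\val(h)+\frac1{p-1}\Big).
\]

Consider the steps from $s$ to $s+1$ with $s_0\le s<s_1$. The conductor decreases strictly at each of them, by Proposition~\ref{prop:drop}(1). It decreases by three or more at no more than $f_{s_0}/3$ steps, and $f_{s+1}\le2$ at no more than two steps. At every other step, $B(x,s+1)$ is oscillating. Thus every $x$ lies in at least
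\[
s_1-s_0-\frac{f_{s_0}}3-2\ \ge\ \frac{e(m-\kappa)}6-4
\]
oscillating balls of levels between $s_0$ and $s_1$, where
\[
\kappa=3\theta_p+9\delta+2\val(h)+\frac2{p-1}.
\]
Applying Lemma~\ref{lem:tree} to the balls of level $s_0$, we get
\begin{equation}\label{eq:localbound}
\Big|\int_{X(K)}\phi\,d\mu_K\Big|\le q^{\,2-e(m-\kappa)/12}.
\end{equation}
Since $q^e=p^{[K:\bQ_p]}$, any integer $\kappa_p\ge\kappa+24$ has the required property.

It remains to show that $\kappa_p=0$ works when $p$ is good and $\theta_p=1/12$. In this case $\kappa\le1/2$. We claim that $e\ge p-1$. Let $\sA'$ be $p^{m-1}$ times the $p$-primary component of $\sA-\sA(x)$. It has order $p$ and geometric class $\alpha/p$. Let $f$ be its conductor along the special fiber $Y$ of the smooth scheme $\calX_{\calO_K}$. Lemma~\ref{lem:tame}, with $j=0$, shows that $f>0$. A K3 surface has no nonzero regular $1$-forms, so $\beta_1=0$ and $\beta_2\neq0$. Then $p\mid f$ by (S3), while $f\le ep/(p-1)$ by (S2). This proves the claim.

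In particular $e\geq 96$, and so
\[
\frac{e(m-\kappa)}{12}-2\ \ge\ \frac{em}{24}-2\ \ge\ \frac{em}{48}.
\]
The proposition now follows from~\eqref{eq:localbound}.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main}}\label{S:proof}

\subsection{The character sum}

\begin{proof}[Proof of Theorem~\ref{thm:Fourier}]
Put $N=\prod_pp^{\kappa_p}$, and write $n=\prod_pp^{m_p}$. The integral in the theorem is
\[
I(\sA)=\prod_wI_w,\qquad I_w=\int_{X(L_w)}\psi(\inv_w\sA)\,d\mu_w .
\]
Every factor has absolute value at most $1$, and almost all equal $1$.

For $p\mid n$, write the $p$-primary component of the geometric class of $\sA$ as $\alpha/p^{m_p}$, with $\alpha$ primitive. Let $\Sigma_p$ be the set of places given by Proposition~\ref{prop:large}. Each $w\in\Sigma_p$ is induced by an $\iota$ with $\val\lambda_\iota(\alpha)<\theta_p$, and we apply Proposition~\ref{prop:local} to the closure $K\simeq L_w$ of $\iota(L)$. This gives
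\[
\prod_{w\in\Sigma_p}|I_w|\ \le\ p^{-[L:k]\max(m_p-\kappa_p,\,0)/(21\cdot48)}.
\]
The sets $\Sigma_p$ are disjoint, and $\prod_pp^{\max(m_p-\kappa_p,0)}\ge n/N$. Multiplying over $p$ proves the theorem.
\end{proof}

\subsection{The measure of the Brauer-Manin set}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
If the geometric class of $\sA$ has order greater than $N$, then $|I(\sA)|<1$. The function $x\mapsto\ev(x)(\sA)$ is then not constant, which proves (1).

For (2), put $\mathscr B=\Br X_L/\Br L$. The kernel of $\mathscr B\to\Br\Xbar$ embeds in $H^1(L,\Pic\Xbar)$. This group depends only on the image of $\Gal(\bar k/L)$ in $\Aut(\Pic\Xbar)$, so its order is at most a constant $C_0$.

Suppose that $[L:k]\ge 23\cdot1008$. By orthogonality of characters, any fiber of $\ev$ has measure at most
\[
\frac1{\#\mathscr B}\sum_{\sA\in\mathscr B}|I(\sA)|.
\]
The group $\Br\Xbar$ has at most $n^{21}$ elements of order $n$. Theorem~\ref{thm:Fourier} therefore gives
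\[
\sum_{\sA\in\mathscr B}|I(\sA)|\ \le\ C_0\sum_{n\ge1}n^{21}\min\big(1,(N/n)^{23}\big).
\]
The right side is finite and independent of $L$.

For extensions of degree less than $23\cdot1008$ we use a theorem of Orr and Skorobogatov \cite[Theorem~5.1]{OS}: for a fixed K3 surface, the order of $(\Br\Xbar)^{\Gal(\bar k/L)}$ is bounded in terms of $[L:k]$. So $\#\mathscr B$ is bounded for these $L$, and (2) holds after enlarging $C$.
\end{proof}

\subsection{Zero-cycles}

\begin{proof}[Proof of Corollary~\ref{cor:Chow}]
It suffices to treat the group $(\bZ/d)^t$. Choose $L$ such that there is a point $o\in X(L)$ and, for each prime power $p^a$ exactly dividing $d$, a class $\sA_p\in\Br X_L$ of $p$-power order whose geometric class has order greater than $p^{a-1}N$. Normalize it so that $\sA_p(o)=0$. By Theorem~\ref{thm:Main}(1), applied to $p^{a-1}\sA_p$, there are a place $w_p$ and a point $x_p\in X(L_{w_p})$ such that $\sA_p(x_p)$ has order at least $p^a$.

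Choose $L'/L$ of degree $t$ in which each $w_p$ splits into places $w_{p,1},\dots,w_{p,t}$. By a theorem of Moret-Bailly~\cite{MB}, finitely many local points on a smooth geometrically integral variety can be approximated by a global point over a finite extension in which the given places split completely. Apply this to a power of $X_{L'}$. We obtain $M/L'$, totally split at the $w_{p,j}$, and points $x_{p,i}\in X(M)$ that are close to $x_p$ above $w_{p,i}$ and close to $o$ above $w_{p,j}$ for $j\ne i$.

Evaluating each $\sA_p$ at one place above each $w_{p,j}$ defines a homomorphism
\[
A_0(X_M)\to\bigoplus_{p\mid d}(\bQ_p/\bZ_p)^t
\]
with finite image. The cycles $x_{p,i}-o$ show that the image contains $(\bZ/d)^t$. A subgroup of a finite abelian group is also isomorphic to a quotient of it, so we are done.
\end{proof}

\begin{remarks}
\
\begin{enumerate}
\item The constant $N$ in Theorem~\ref{thm:Fourier} cannot always be taken to be $1$. The transcendental quaternion class of~\cite{HV} obstructs the Hasse principle, so its sum of invariants is identically $1/2$ and $I(\sA)=-1$.
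\item Theorem~\ref{thm:Main} bounds the closure of $X(L)$ from above only. We do not prove that this closure equals the Brauer-Manin set, or that $X(L)$ is ever Zariski dense when $\rho=1$. These two questions, raised at the end of~\cite[\S7]{HVV}, are not settled here. For recent results on the sufficiency of the obstruction for certain K3 surfaces of higher Picard rank, see~\cite{CTS}.
\end{enumerate}
\end{remarks}

\end{document}
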